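\documentclass[12pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Vb}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\renewcommand{\k}{\mathfrak{k}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\renewcommand{\o}{\mathfrak{o}}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\gm}{\gamma}
\newcommand{\tp}{\otimes}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ch}{\mathrm{ch}\,}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ul}{\check U}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
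\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Quantum conjugacy classes at roots of unity\\ and the quantum Humphreys conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the quantum analogue of Humphreys' conjecture on modules of minimal dimension. The De Concini--Kac quantum group at a root of unity of odd order $\ell$ has a module of dimension $\ell^{\frac12\dim O}$ over every conjugacy class $O$ if and only if $\ell$ is prime to the bad primes and to the order of the centre of the group.
\end{abstract}
{\small \underline{AMS classification codes}: 17B10, 17B37, 20G42.}

\section{Introduction}
In this paper, we specialize quantum conjugacy classes to roots of unity and obtain from them modules of the smallest possible dimension. Let $\g$ be a complex simple Lie algebra, $\La$ a lattice between its root lattice $Q$ and weight lattice $P$, and $G_\La$ the corresponding algebraic group. Let $\ve$ be a root of unity of odd order $\ell>1$, prime to $3$ in type $G_2$. De Concini, Kac and Procesi attached a conjugacy class $O\subset G_\La$ to every irreducible module over the quantum group $U^\La_\ve(\g)$, and conjectured that its dimension is divisible by $\ell^{\frac12\dim O}$, \cite{DKP}. For results on this lower bound, under various restrictions on $O$ or $\ell$, see \cite{Ca,CCC,Kr,Se}. Our concern is whether the bound is attained. A module of dimension exactly $\ell^{\frac12\dim O}$ is called \emph{small}.

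For modular Lie algebras, existence of small modules is Humphreys' conjecture, \cite{Hu}, which was proved by Premet and Topley, \cite{PT}. The quantum problem was posed by Carnovale and Simion, \cite{CS}. Under coprimality conditions on $\ell$, they reduced it to rigid classes by parabolic induction, and they solved it for $\mathfrak{sl}(n)$ with $\ell$ prime to $n!$. They also noticed an obstruction coming from the centre of $G_\La$. Rigid classes cannot be reached by induction. Moreover, the centralizer of the semisimple part of a rigid element need not be a Levi subgroup, and then it has no natural counterpart in the quantum group. This difficulty has no analogue for Lie algebras in good characteristic. It already occurs for the sphere $SO(2n+1)/SO(2n)$.

We prove that \emph{small modules exist for all classes in $G_\La$ if and only if $\ell$ is prime to $|\La/Q|$ and to the bad primes of $\g$} (Theorem \ref{main}). No lower bound on $\ell$ is imposed. In particular, in types $B$, $C$, $D$ they exist for every odd $\ell$. For a semisimple class we settle the question for each $\ell$ separately: in the simply connected case, the class of $s$ has a small module if and only if $s$ is an $\ell$-th power in the centre of its centralizer (Theorem \ref{semisimple}).

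Our starting point is Mudrov's realization of non-Levi semisimple classes by operators on an irreducible module of highest weight, \cite{M1,M2}. We attach such a module to an arbitrary class, using a multiplicity-free maximal ideal for the classical centralizer. Multiplicity-free primitive ideals exist by \cite{Pr3}, and maximal ones by \cite{LMM,MM}. We bound the growth of the resulting operator algebra while $q$ is generic, and then set $q=\ve$. The quantum Frobenius map stretches weights by $\ell$, so the algebra has rank at most $\ell^{\dim O}$ along $O$. Joseph polynomials show that this rank is not zero. The idea of specializing primitive quotients comes from Premet's work in characteristic $p$, see e.g. \cite{Pr2}. We need neither $W$-algebras nor localization on the quantum flag manifold, \cite{Ta}. Roots of unity of even order are not treated. When $\ell$ violates the above conditions, we do not determine which individual non-semisimple classes have small modules.

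The paper is organized as follows. Section \ref{QG} collects known facts about quantum groups at roots of unity. In Section \ref{HW} we introduce the highest weight module and compute its character. The growth of its operator algebra is estimated in Section \ref{Growth}, and the specialization is studied in Section \ref{Spec}. Section \ref{Small} contains the main theorem, whose proof is completed in the last section by an analysis of semisimple classes. The appendix supplies the lower bound in the range of $\ell$ that we need.

\section{Quantum group at a root of unity}
\label{QG}
Let $G=G_P$ be the simply connected group, $T$ a maximal torus with Lie algebra $\h$, and $N_\pm$ opposite maximal unipotent subgroups. We write $R\supset R^+\supset\Pi$ for the roots, positive roots and simple roots, $W$ for the Weyl group, and $\rho$ for the half-sum of $R^+$. We identify $\h$ with $\h^*$ by the invariant inner product such that $(\al,\al)=2$ for short roots. For $\nu\in Q$ and an invertible scalar $c$, the point $c^\nu$ of $T$ is defined by $\mu(c^\nu)=c^{(\mu,\nu)}$, $\mu\in P$.

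The integer $\ell>1$ is always odd, and prime to $3$ in type $G_2$. A prime is bad if it divides a coefficient of the highest root, and $\ell$ is good if no bad prime divides it. By \cite[I.4]{SS},
\begin{equation}
\label{torsion}
\mbox{if $p$ is not bad, then $Q/\Z\Psi$ has no $p$-torsion for any subset $\Psi\subset R$.}
\end{equation}

Put $\F=\C((\hbar))$, $q=\ve e^{\hbar}$, and $q_\al=q^{(\al,\al)/2}$. Note that $q$ is not a root of unity. Let $U_q(\g)$ be the quantum group over $\F$ with generators $e_\al,f_\al$, $\al\in\Pi$, and $\tau_\mu=q^{h_\mu}$, $\mu\in P$. The relations and the comultiplication are those of \cite{Ja2}:
$$
\Delta(e_\al)=e_\al\tp1+\tau_\al\tp e_\al,\qquad \Delta(f_\al)=f_\al\tp\tau_{-\al}+1\tp f_\al .
$$
Denote by $U_q$ and $U_\hbar$ the subalgebras generated by $e_\al$, $f_\al\tau_\al$, $\tau_{2\mu}$ over $\F$ and $\C[[\hbar]]$, respectively, and put $U_\ve=U_\hbar/\hbar U_\hbar$. These algebras are $Q$-graded. Let $\Ul_\hbar$ be Lusztig's $\C[[\hbar]]$-form with divided powers, and $\Ul_\ve$ its reduction modulo $\hbar$. We use the following facts.

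\begin{enumerate}
\item[(F1)] Let $e_\al,f_\al$, $\al\in R^+$, be Lusztig's root vectors. The ordered monomials in $\bar e_\al=(q_\al-q_\al^{-1})e_\al$, $\bar f_\al=(q_\al-q_\al^{-1})f_\al\tau_\al$ and $\tau_{2\mu}$ form a basis of $U_\hbar$ and span a $\Z[q^{\pm1}]$-subalgebra $U_\Z$. The $m$-th powers of these generators become central when $q$ is specialized to a complex root of unity of odd order $m\geqslant1$, prime to $3$ in type $G_2$. See \cite{DK1,DP,HL}.
\item[(F2)] The algebra $U_\ve$ is finite over the central subalgebra $Z_0$ generated by the $\ell$-th powers. There is an isomorphism $Z_0\simeq\C[G^0]$, where $G^0=N_+TN_-$. It sends $\tau_{2\mu}^\ell$ to the character $\mu$ of the middle factor. The elements $\bar f_\al^\ell$ and $\bar e_\al^\ell$ generate over $\Z[\ve]$ the coordinate rings of the group schemes $N_+$ and $N_-$, respectively. See \cite{DKP,DP}.
\item[(F3)] The adjoint action of $\Ul_\hbar$ preserves $U_\hbar$. The subalgebra $Z_0$ is $\Ul_\ve$-stable. The action on it factors through the quantum Frobenius map $\Ul_\ve\to U(\g)$ and gives the infinitesimal conjugation action on $\C[G^0]$. See \cite{DKP}, \cite[3.2]{BK}, \cite{LTV}.
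\item[(F4)] For $g\in G^0$ let $U_g$ be the fibre of $U_\ve$ at $g$. Up to isomorphism, this algebra depends only on the conjugacy class of $g$, \cite[6.6]{DKP}.
\end{enumerate}
Other common conventions in (F2) replace a class by its inverse, which does not affect our statements.

The De Concini--Kac algebra $U^\La_\ve(\g)$ has generators $e_\al,f_\al$ and $\tau_\mu$, $\mu\in\La$. A character $\eta$ of its $\ell$-centre defines a finite dimensional quotient $U^\La_\eta$ and a point $\pi(\eta)$ in the big cell of $G_\La$. The algebra $U_\eta^\La$ depends only on the class $O$ of $\pi(\eta)$, and restriction of modules from $P$ to $\La$ is compatible with the isogeny $G\to G_\La$, see \cite[Section 3]{CS}. A $U^\La_\eta$-module is \emph{small} if its dimension is $\ell^{\frac12\dim O}$. Since $P=2P+\ell P$, we have $U^P_\eta\simeq U_{\pi(\eta)}$.

Let $A_q\subset U_q$ be the locally finite part for the adjoint action. It is a subalgebra containing $\tau_{-2\mu}$ for all dominant $\mu$, \cite{JL}. Put $A_\hbar=A_q\cap U_\hbar$, and let $A_\ve$ be its image in $U_\ve$. Every element of $A_\hbar$ lies in a $\Ul_\hbar$-submodule that is free of finite rank.

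\begin{lemma}
\label{finite}
We have $\C[G]\subset A_\ve$. For every $y\in U_\ve$, the element $y\tau_{-2n\ell\rho}$ lies in $A_\ve$ once $n$ is large.
\end{lemma}
\begin{proof}
For dominant $\mu$, the function $\tau_{-2\mu}^\ell$ is the diagonal matrix coefficient of the lowest vector in the irreducible $G$-module of lowest weight $-\mu$. These functions generate $\C[G]$ as a $\g$-module, so the first claim follows from (F3). Applying $\ad(e_\al)$ and $\ad(f_\al)$ to $\tau_{-2\rho}$, we see that $e_\al\tau_{-2\rho}$ and $f_\al\tau_\al\tau_{-2\rho}$ lie in $A_\hbar$. This gives the second claim.
\end{proof}

\section{The module $L$ and its character}
\label{HW}
Fix $s\in T$. Its centralizer $K$ is connected and reductive. Let $\k$ be its Lie algebra, $R_\k$ its root system, and $\kappa$ the half-sum of $R_\k^+=R_\k\cap R^+$. For $\la\in\h^*$ put $\Psi=\{\al\in R_\k\,|\,(\la,\al^\vee)\in\Z\}$. We call $t\in T$ \emph{admissible} for $(s,\la)$ if
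\begin{equation}
\label{adm}
t^\ell=s,\qquad \al(t)=\ve^{2(\la,\al)}\quad\mbox{for all }\al\in\Psi .
\end{equation}
In Sections \ref{HW}--\ref{Spec} we assume that such a point is given. Put $x=t\exp(2\hbar\la)\in T(\C[[\hbar]])$. For $\al\in R$ and $m\in\Z$,
\begin{equation}
\label{integral}
\al(x)=q_\al^{2m}\quad\Longleftrightarrow\quad\al\in\Psi\ \mbox{ and }\ m=(\la,\al^\vee).
\end{equation}
Indeed, the constant term of the left equality forces $\al(s)=1$, and the linear term gives $m$. The converse is (\ref{adm}).

We consider $Q$-graded $U_q$-modules on which $\tau_{2\mu}$ acts in degree $\nu$ by $\mu(x)q^{2(\mu,\nu-\rho)}$. A choice of square root of $x$ makes them $U_q(\g)$-modules. Let $M(\nu)$ be the Verma module generated in degree $\nu$, and $L(\nu)$ its irreducible quotient. In parallel, we consider $Q$-graded $\k$-modules whose component of degree $\nu$ has weight $\la+\nu-\kappa$. Their Verma and irreducible modules are denoted by $M'(\nu)$ and $L'(\nu)$. Set
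$$
L=L(0),\qquad L'=L'(0).
$$
There is no subalgebra $U_q(\k)$ to relate these two modules, so we compare them by deformation. The method is that of Soergel \cite{So}, in the moment graph form of \cite{BM,F2}. We give the details because $x$ need not be of the form $q^{2\la}$.

Let $S$ be the completed local ring of $\h\tp\F$ at zero, and $\xi\in\h\tp S$ the tautological point. Replace $x$ with $xe^\xi$ on the quantum side, and $\la$ with $\la+\xi$ on the classical side. Up to a unit, the Shapovalov determinant of $M(\nu)$ in degree $\nu-\bt$ is
$$
\prod_{\al\in R^+}\prod_{m\geqslant1}\bigl(\al(xe^\xi)q^{2(\al,\nu)}-q_\al^{2m}\bigr)^{\wp(\bt-m\al)},
$$
where $\wp$ is Kostant's partition function, \cite{DK1}. By (\ref{integral}), a factor is invertible in $S$ unless $\al\in\Psi$ and $m=(\la+\nu,\al^\vee)$, and then it is a unit times $(\al,\xi)$. The same holds for the classical factors $(\la+\nu+\xi,\al^\vee)-m$. Let the Weyl group $W_\Psi$ act on $Q$ by $w\circ\nu=w(\la+\nu)-\la$, and let $\si_\al$ denote the reflection in $\al$. Over the residue field of a prime $\p\subset S$, Jantzen's sum formula has the same form on both sides:
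\begin{equation}
\label{sum}
\sum_{i>0}\ch M(\nu)^i=\sum_\al\ch M(\si_\al\circ\nu),
\end{equation}
where $\al$ runs over the positive roots of $\Psi$ such that $(\al,\xi)\in\p$ and $\si_\al\circ\nu<\nu$. In particular, the composition factors of $M(\nu)$ are labelled by elements of $W_\Psi\circ\nu$.

We work in the block of $\Gamma=W_\Psi\circ0$. Enumerate $\Gamma=\{\nu_0,\nu_1,\ldots\}$ so that $\nu_i<\nu_j$ implies $i<j$. Recall the standard properties of the deformed category $\mathcal O$ over $S$ and over its completed localizations, \cite{So,F1}. They depend only on the triangular decomposition and on (\ref{sum}), so they hold on both sides.
\begin{itemize}
\item Each $L(\nu)$ has a projective cover $\mathcal P(\nu)$, whose endomorphism ring is local. It has a Verma flag, with higher Verma modules as submodules, and $\bigl(\mathcal P(\nu):M(\nu')\bigr)=[M(\nu'):L(\nu)]$. The right-hand side is computed over the residue field.
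\item Base change preserves projectivity. If $\mathcal P$ is projective and $X$ has a Verma flag, then $\Hom(\mathcal P,X)$ is free of finite rank and commutes with base change.
\end{itemize}

Put $\Vb=\Hom(\mathcal P(\nu_0),-)$. Over the fraction field of $S$, a projective module $\mathcal P$ is a direct sum of irreducible Verma modules. So $N=\Vb\mathcal P$ is a lattice in a $\Gamma$-graded vector space. Write $N^j$, $N^{\leqslant j}$, $N^{<j}$ for its projections to the corresponding sums of components. Let $C^j\subset N^{<j}$ be the kernel of $N^{\leqslant j}\to N^j$.

\begin{lemma}
\label{V}
The following holds on both the quantum and the classical side.
\begin{enumerate}
\item The module $\Vb M(\nu_j)$ is free of rank one, and the modules $N^{\leqslant j}$, $N^j$ are free.
\item Let $\p$ be a prime of height one. If $(\al,\xi)\in\p$ for some $\al\in\Psi$ with $\si_\al\circ\nu_j=\nu_i$, $i<j$, then $C^j_\p$ is obtained from $N^{<j}_\p$ by multiplying the $i$-th component by $(\al,\xi)$. Otherwise $C^j_\p=N^{<j}_\p$.
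\item $\End(\mathcal P)$ is the ring of graded endomorphisms of $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
1) Consider first the residue field of $S$. The only irreducible Verma module in the block is $M(\nu_0)$. The negative nilpotent subalgebra is a Noetherian domain, and Verma modules are free of rank one over it. Hence every non-zero submodule of $M(\nu_j)$ contains $M(\nu_0)$, and $[M(\nu_j):L(\nu_0)]=1$ by additivity of rank. Therefore $\Vb M(\nu_j)\simeq S$ over $S$.

The module $N^{\leqslant j}$ is the image under $\Vb$ of a quotient of $\mathcal P$ with a Verma flag, so it is free. The module $N^j$ is the image of the composition map $N\to\Hom(\mathcal P,M(\nu_j))^*$. Over the residue field, $\Vb$ kills no non-zero map $\mathcal P\to M(\nu_j)$, because the image of such a map contains $M(\nu_0)$. By Nakayama's lemma the composition map is onto, and $N^j$ is free.

2) Pass to the completion $\hat S_\p$. By (\ref{sum}), the blocks are singletons or, if $(\al,\xi)\in\p$, pairs $\nu<\nu'=\si_\al\circ\nu$. In the latter case $[M(\nu'):L(\nu)]=1$. The indecomposable projectives are then $M(\nu')$ and an extension $E$ with submodule $M(\nu')$ and quotient $M(\nu)$. We claim that
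$$
\End(E)=\{(a,b)\in\hat S_\p^2\,|\,a\equiv b \bmod (\al,\xi)\}.
$$
The inclusion $\subset$ holds because $\End(E)$ is local. Put $y=xq^{2\nu}$, so that $xq^{2\nu'}=\si_\al y\neq y$. By the Harish-Chandra isomorphism, the centre of $U_q$ provides the pairs $\bigl(f(ye^\xi),f(ye^{\si_\al\xi})\bigr)$ with $f\in\F[T]^W$. Modulo $\p$, the point $ye^\xi$ has trivial stabilizer in $W$, since such a stabilizer fixes both $y$ and the hyperplane $\al^\perp$ pointwise. So $T\to T/W$ is \'etale at this point, and for some $f$ the difference of the two entries has valuation one. This proves the claim. On the classical side, use the Harish-Chandra isomorphism for $\k$ in the same way.

Every Verma module occurs once in $\mathcal P(\nu_0)$, so the component of $\mathcal P(\nu_0)\tp\hat S_\p$ in this block is $E$. Thus the component of $N\tp\hat S_\p$ is a direct sum of copies of $\Vb E=\End(E)$ and of $\Vb M(\nu')\simeq\hat S_\p$. This gives 2).

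3) The natural map from the free module $\End(\mathcal P)$ to the torsion-free module of graded endomorphisms is injective. It therefore suffices to check surjectivity over each $\hat S_\p$ with $\p$ of height one. Singleton blocks are clear. In a block $\{\nu,\nu'\}$ let $X$ be projective. A graded map $\Vb E\to\Vb X$ is $\End(E)$-linear, so it comes from $\Vb X=\Hom(E,X)$. A graded map $\Vb M(\nu')\to\Vb X$ lands in $\Vb X'$, where $X'\subset X$ is the step of the Verma flag formed by the copies of $M(\nu')$. So it also comes from a homomorphism.
\end{proof}

\begin{propn}
\label{char}
There is an element $a=\sum_{\nu\in\Gamma}a_\nu e^\nu\in\Z[Q]$ such that
$$
\ch L=\frac{a}{\prod_{\al\in R^+}(1-e^{-\al})},\qquad \ch L'=\frac{a}{\prod_{\al\in R^+_\k}(1-e^{-\al})}.
$$
\end{propn}
\begin{proof}
Let $N$ and $N'$ come from projective modules on either side. We claim that any graded map $f\colon N^{<j}\to N'^{<j}$ extends to a graded map $N^{\leqslant j}\to N'^{\leqslant j}$. The module $C'^j$ is free by Lemma \ref{V}(1), so the inclusion $f(C^j)\subset C'^j$ can be checked at primes of height one. There it follows from Lemma \ref{V}(2). Hence $f$ induces a map $N^j=N^{\leqslant j}/C^j\to N'^{<j}/C'^j$. As $N^j$ is free, this map lifts to $f_j\colon N^j\to N'^j$. Since $N'^{\leqslant j}$ is the fibre product of $N'^{<j}$ and $N'^j$ over $N'^{<j}/C'^j$, the pair $(f,f_j)$ is the required extension.

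Now let $N$ and $N'$ come from the projective covers of $L(\nu_j)$ and $L'(\nu_j)$. Then $N^{\leqslant j}\simeq S\simeq N'^{\leqslant j}$. Extend this isomorphism and its inverse to graded maps $N\to N'$ and $N'\to N$. By Lemma \ref{V}(3), their compositions lie in local rings. They act as $1$ on the $j$-th component, so they are invertible. Comparing the ranks of the components, we get $[M(\nu_i):L(\nu_j)]=[M'(\nu_i):L'(\nu_j)]$ for all $i,j$. It remains to invert this matrix.
\end{proof}

\section{Growth of the operator algebra}
\label{Growth}
For $\mu\in P$ put $|\mu|=\sum_{\al\in R^+}(\mu,\al^\vee)$. Let $X$ be a locally finite module over $G$ or $U_q(\g)$ with finite multiplicities. Denote by $X_{\leqslant n}$ the sum of its irreducible submodules whose highest weights satisfy $|\mu|\leqslant n$, and put $\gm_X(n)=\dim X_{\leqslant n}$. For a conjugacy class $O$ we abbreviate $\gm_{\C[\bar O]}$ to $\gm_O$.

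\begin{lemma}
\label{volume}
Let $O$ be a conjugacy class of dimension $D$.
\begin{enumerate}
\item The limit $v(O)=\lim_{n\to\infty} n^{-D}\gm_O(n)$ exists and is positive.
\item Let $X$ be a finitely generated equivariant $\C[G]$-module with support $\bar O$ and length one at the generic point. Then $\limsup n^{-D}\gm_X(n)\leqslant v(O)$.
\end{enumerate}
\end{lemma}
\begin{proof}
1) The subspaces $\C[\bar O]_{\leqslant n}$ are finite dimensional and form an algebra filtration. The associated graded algebra is Popov's contraction. It is finitely generated of Krull dimension $D$, see \cite{Po} and \cite[\S\S15,16]{Gr}. Now apply the Hilbert--Serre theorem.

2) The closure $\bar O$ consists of finitely many classes. So $X$ has a finite equivariant filtration whose quotients are torsion-free modules over closures of classes $O'\subset\bar O$. Exactly one quotient has $O'=O$, and its rank is one. A quotient $Y$ of rank $r$ embeds in $\C[\bar O']^r$ as a $\C[G]$-module. The components of this embedding lie in a finite dimensional $G$-submodule of $\Hom_{\C[G]}(Y,\C[\bar O'])$. Hence $\gm_Y(n)\leqslant r\gm_{O'}(n+c)$ for a constant $c$. The function $\gm$ is additive on exact sequences, so 2) follows from 1).
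\end{proof}

From now until the end of Section \ref{Spec} we impose the following condition.
\begin{enumerate}
\item[(MF)] The weight $\la$ is dominant, that is, $(\la,\al^\vee)\geqslant0$ for all positive $\al\in\Psi$. The ideal $I=\mathrm{Ann}\,L'\subset U(\k)$ is multiplicity free: the support of $\mathrm{gr}\,U(\k)/I$ is the closure of a nilpotent orbit $K\cdot e$, and its length at the generic point is one.
\end{enumerate}
Let $O$ be the class of $s\exp(e)$, and $D=\dim G/K+\dim K\cdot e$ its dimension. Denote by $\Ac$ the image of $A_q$ in $\End(L)$.

For example, $\la=\kappa$ satisfies (MF) with $e=0$. Then $\ch L=\prod_{\al\in R^+\setminus R_\k}(1-e^{-\al})^{-1}$, and $\Ac$ is the operator realization of a semisimple class in the sense of \cite{M1,M2}.

\begin{propn}
\label{growth}
We have $\limsup n^{-D}\gm_\Ac(n)\leqslant v(O)$.
\end{propn}
\begin{proof}
Let $V$ be an irreducible $G$-module with weights in $Q$, and $V_q$ its quantum counterpart. The multiplicity of $V_q$ in $\Ac$ is at most
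$$
\dim\Hom_{U_q(\g)}(V_q\tp L,L)=\dim\Hom_{U_q(\g)}(L,V_q^*\tp L)\leqslant[V_q^*\tp L:L].
$$
As $\la$ is dominant, $L$ is not a subquotient of $M(\nu)$ for $\nu\neq0$. So the last number is the coefficient of $\ch M(0)$ in $\ch(V_q^*\tp L)$. By Proposition \ref{char} it equals $\sum_\nu a_\nu\dim V[\nu]$.

On the classical side, $M'(0)$ is projective and $U(\k)/I$ is the locally finite part of $\Hom_\C(M'(0),L')$, \cite[Kapitel 6]{Ja1}. Therefore
$$
\dim\Hom_K\bigl(V,U(\k)/I\bigr)=[V^*\tp L':L']=\sum_\nu a_\nu\dim V[\nu].
$$
By Frobenius reciprocity, this is the multiplicity of $V$ in $X=\bigl(\C[G]\tp\mathrm{gr}\,U(\k)/I\bigr)^K$. Thus $\gm_\Ac\leqslant\gm_X$.

The module $X$ is a coherent equivariant sheaf on $G\times^K\mathcal N$, where $\mathcal N\subset\k$ is the nilpotent cone. The map $(g,y)\mapsto gs\exp(y)g^{-1}$ identifies this variety with the fibre of $G\to T/W$ through $s$, \cite[3.10]{Sl}. By (MF), Lemma \ref{volume}(2) applies to $X$.
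\end{proof}

\section{Specialization at $q=\ve$}
\label{Spec}
Let $B_\hbar$ be the image of $U_\hbar$ in $\End(L)$, and put $B_\ve=B_\hbar/\hbar B_\hbar$. The annihilator of $L$ in $U_\hbar$ is $\Ul_\hbar$-stable, so $B_\ve$ is a quotient of $U_\ve$ as a $\Ul_\ve$-module algebra. Its fibre $B_g$ at $g\in G^0$ is a quotient of $U_g$. For a class $O'$, let $J(O')\subset Z_0$ denote the ideal of functions vanishing on $O'\cap G^0$.

\begin{lemma}
\label{rank}
For every class $O'$, the number $r(O')=\dim B_g$ does not depend on $g\in O'\cap G^0$. If $r(O')>0$, then $\dim O'\leqslant D$. Furthermore, $r(O)\leqslant\ell^D$.
\end{lemma}
\begin{proof}
By (F3) and the formula for the coproduct of divided powers, the operators $\ad(e_\al^{(\ell)})$ and $\ad(f_\al^{(\ell)})$ on the $Z_0$-module $B_\ve$ satisfy the Leibniz rule with respect to the corresponding vector fields on $G^0$. Hence the Fitting ideals of $B_\ve$ are $\g$-stable. A $\g$-stable ideal that vanishes at one point of the irreducible variety $O'\cap G^0$ vanishes on all of it. This proves the first claim.

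Put $r=r(O')$ and $B'=B_\ve/J(O')B_\ve$. By Lemma \ref{finite}, the image of $A_\ve$ in $B'$ contains $r$ elements that are linearly independent over $\C[\bar O']$. Let $Y$ be the finite dimensional $\Ul_\ve$-module they generate, and put $Y_n=\C[\bar O']_{\leqslant n}Y$. This is a $\Ul_\ve$-submodule, and
$$
\dim Y_n\geqslant r\gm_{O'}(n).
$$
The Frobenius map multiplies weights by $\ell$. So all weights $\mu'$ of $Y_n$ satisfy $|\mu'|\leqslant\ell n+c$, with $c$ independent of $n$.

By Lemma \ref{finite} again, $Y_n$ lies in the image of $A_\hbar$. Hence it is a subquotient of $X/\hbar X$ for some $\Ul_\hbar$-submodule $X\subset\Ac\cap B_\hbar$ that is free of finite rank. Composition factors are determined by characters. So $X/\hbar X$ has the same composition factors as a sum $\bigoplus_\mu W(\mu)^{m_\mu}$ of Weyl modules, where $m_\mu$ does not exceed the multiplicity of the highest weight $\mu$ in $\Ac$.

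Suppose that an irreducible $\Ul_\ve$-module $E$ of highest weight $\mu'$ is a composition factor of $W(\mu)$. The Steinberg module $\mathrm{St}=W((\ell-1)\rho)$ is injective among finite dimensional weight modules, \cite{APW,An}. So $\mathrm{St}\tp\mathrm{St}^*\tp E$ is injective and contains $E$, and it receives a non-zero map from $W(\mu)$. Thus $\mu$ is one of its weights, and $|\mu|\leqslant|\mu'|+2(\ell-1)|\rho|$.

It follows that all composition factors of $Y_n$ come from Weyl modules with $|\mu|\leqslant\ell n+c'$, where $c'=c+2(\ell-1)|\rho|$. Therefore
$$
r\gm_{O'}(n)\leqslant\dim Y_n\leqslant\gm_\Ac(\ell n+c').
$$
By Proposition \ref{growth}, $\limsup n^{-D}r\gm_{O'}(n)\leqslant\ell^Dv(O)$. The two remaining claims now follow from Lemma \ref{volume}(1).
\end{proof}

We still have to show that $B_\ve$ does not vanish on $O$. Recall the notion of multidegree, \cite[8.5]{MS}. Consider a polynomial ring whose generators have degrees $-\al$, with $\al$ ranging over a subset of $R^+$, and a finitely generated $Q$-graded module $X$ over it. Expand the Laurent polynomial $\ch X\prod_\al(1-e^{-\al})$ as a power series on $\h$. Its lowest homogeneous term is $\sum_Yr_Yp_Y$. Here $Y$ runs over the components of maximal dimension in the support of $X$, and $r_Y>0$ are their multiplicities. The multidegree $p_Y$ is a non-empty sum of products of $\mathrm{codim}\,Y$ positive roots.

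Put $\n_\k=\mathrm{Lie}(N_+\cap K)$. For a nilpotent $e'\in\k$, the intersection $K\cdot e'\cap\n_\k$ has pure dimension $\frac12\dim K\cdot e'$, \cite{Sp}. The closures of its components are called orbital varieties. Their multidegrees in $\n_\k$ span an irreducible module $\mathrm{Sp}(e')$ over the Weyl group of $K$, namely the Springer representation, and different orbits give non-isomorphic modules, \cite{Jo,Ho}. The components of maximal dimension in the associated variety of $L'$ are orbital varieties for $e$, \cite{Jo}.

\begin{lemma}
\label{support}
We have $r(O)>0$.
\end{lemma}
\begin{proof}
Let $a_{\min}$ be the lowest homogeneous term of the numerator $a$ from Proposition \ref{char}. Computing it from the $\C[\n_\k]$-module $\mathrm{gr}\,L'$, we find
\begin{equation}
\label{amin}
0\neq a_{\min}\in\mathrm{Sp}(e),\qquad\deg a_{\min}=|R_\k^+|-\tfrac12\dim K\cdot e=|R^+|-\tfrac12D .
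\end{equation}

Let $L_\hbar\subset L$ be the $U_\hbar$-submodule generated by the highest vector, and $L_\ve=L_\hbar/\hbar L_\hbar$. The homogeneous components of $L_\hbar$ are free of finite rank, so $L_\ve$ is a $B_\ve$-module with the same character as $L$. The central elements $\bar e_\al^\ell$ act on it by zero, and $\tau_{2\mu}^\ell$ acts by $\mu(t)^\ell=\mu(s)$. Thus $L_\ve$ is a finitely generated graded module over $\C[N_+s]$, whose generators have degrees $-\ell\al$. Split it according to the cosets of $\ell Q$ and compute the lowest term of
$$
\ch L_\ve\prod_{\al\in R^+}(1-e^{-\ell\al})=a\prod_{\al\in R^+}\frac{1-e^{-\ell\al}}{1-e^{-\al}} .
$$
We find that $a_{\min}$ is a positive combination of the multidegrees $p_Y$, where $Y\subset N_+s$ runs over the components of maximal dimension in the support of $L_\ve$. By (\ref{amin}), $\dim Y=\frac12D$.

The set $N_+s$ meets only finitely many classes. So a dense subset of $Y$ lies in the class $O'$ of some $s\exp(e')$, with $e'\in\k$ nilpotent. The fibre of $L_\ve$ at $g\in Y\cap O'$ is a non-zero $B_g$-module. Hence $r(O')>0$, and $\dim O'\leqslant D$ by Lemma \ref{rank}.

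Let $\m$ be the product of the root subgroups for $\al\in R^+\setminus R_\k$. The map $(n,y)\mapsto ns\exp(y)n^{-1}$ is a $T$-equivariant isomorphism $\m\times\n_\k\to N_+s$, cf. \cite[9.3]{Bo}. It identifies $O'\cap N_+s$ with $\m\times(K\cdot e'\cap\n_\k)$, which has pure dimension $\frac12\dim O'\leqslant\dim Y$. Therefore $Y$ is the product of $\m$ and an orbital variety for $e'$, and $p_Y\in\mathrm{Sp}(e')$. The sum of the spaces $\mathrm{Sp}(e')$ over different orbits is direct. By (\ref{amin}), $O'=O$ for some $Y$.
\end{proof}

\begin{corollary}
\label{upper}
For every $g\in O\cap G^0$ we have $0<\dim B_g\leqslant\ell^D$. In particular, $U_g$ has an irreducible module of dimension at most $\ell^{D/2}$.
\end{corollary}

\section{Small modules}
\label{Small}
It remains to find $\la$ and $t$ for a given class. The weight is provided by the following classical result.

\begin{thm}[\cite{LMM,MM}]
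\label{ideals}
For every nilpotent orbit in a complex reductive Lie algebra $\k$, there is a multiplicity-free maximal ideal in $U(\k)$ whose associated variety is the closure of this orbit.
\end{thm}

Namely, one takes the unipotent ideal of the orbit. It is the kernel of a homomorphism from $U(\k)$ to a filtered quantization of $\C[K\cdot e]$, so it is multiplicity free. Its maximality is proved in \cite{LMM} for linear classical groups and in \cite{MM} in general. Every maximal ideal is the annihilator of $L'$ for a dominant $\la$, \cite{Dix}. So (MF) can be satisfied for every $e$.

\begin{lemma}
\label{root}
Suppose that $\ell$ is good. For any $s\in T$ and $\la\in\h^*$, there is a coset of $Z(G)^\ell$ in $Z(G)$ such that $(zs,\la)$ has an admissible point for every $z$ in this coset.
\end{lemma}
\begin{proof}
Consider the character $\ell\nu\mapsto\nu(s)$ of $\ell Q$ and the character $\bt\mapsto\ve^{2(\la,\bt)}$ of $\Z\Psi$. If $\ell\nu\in\Z\Psi$, then $\nu\in\Z\Psi$ by (\ref{torsion}), and both characters take the value $1$ at $\ell\nu$. So they have a common extension to $P$, which is a point $t\in T$. The element $z=t^\ell s^{-1}$ is killed by $Q$, hence it is central. The elements $zs$ and $s$ have the same centralizer, and $t$ is admissible for $(zs,\la)$. Finally, $t$ can be multiplied by any element of $Z(G)$.
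\end{proof}

\begin{thm}
\label{main}
Let $\ell>1$ be odd, and prime to $3$ in type $G_2$.
\begin{enumerate}
\item The algebra $U^\La_\eta$ has a small module for every $\eta$ if and only if $\ell$ is good and prime to $|\La/Q|$.
\item Suppose that $\ell$ is good and prime to $|P/Q|$. Then all small modules are irreducible, and $\ell^{\frac12\dim O}$ is the minimal dimension of a non-zero module over each class $O$. For every $O\subset G$, the module $L$ can be chosen so that $B_g$ is the full matrix algebra of size $\ell^{\frac12\dim O}$ at all $g\in O\cap G^0$.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose that $\ell$ is good and prime to $|\La/Q|=|Z(G_\La)|$. Lift the class of $\pi(\eta)$ to the class of an element $s\exp(e)\in G$, with $s\in T$ and $e\in\k$ nilpotent. Choose $\la$ satisfying (MF) by Theorem \ref{ideals}. The group $Z(G)^\ell$ maps onto $Z(G_\La)$. So the element $z$ in Lemma \ref{root} can be taken in the kernel of $G\to G_\La$. Replacing $s$ with $zs$, we may assume that $(s,\la)$ has an admissible point.

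Let $O$ be the class of $s\exp(e)$, $D$ its dimension, and $g\in O\cap G^0$. By Corollary \ref{upper}, $0<\dim B_g\leqslant\ell^D$. By Lemma \ref{lower}, an irreducible $B_g$-module has dimension at least $\ell^{D/2}$. Hence $B_g$ is the matrix algebra of size $\ell^{D/2}$. Restricting its irreducible module from $U^P_\ve(\g)$ to $U^\La_\ve(\g)$, we get a small module over an algebra isomorphic to $U^\La_\eta$.

This proves sufficiency in 1). It also proves 2), by Lemma \ref{lower} and because $U^\La_\eta$ is isomorphic to some $U_g$ when $\ell$ is prime to $|P/\La|$, \cite[Section 4]{CS}. Necessity in 1) is Corollary \ref{necessity} below.
\end{proof}

Outside type $A$, a good $\ell$ is automatically prime to $|P/Q|$.

\section{Semisimple classes}
In this section $\ell$ is not assumed to be good. Let $s\in T$ have centralizer $K$, and put $d=|R^+\setminus R_\k|=\frac12\dim G/K$.

For $t\in T$, let $V(t)$ be the irreducible graded $U_\ve$-module with a highest vector $v$ of degree zero such that $\tau_{2\mu}v=\mu(t)\ve^{-2(\mu,\rho)}v$. Homogeneous central elements of non-zero degree act on it by zero, so it is a $U_s$-module for $s=t^\ell$. Every irreducible $U_s$-module has this form. Indeed, the positive and negative nilpotent subalgebras of $U_s$ are local. So an irreducible module is a quotient of a baby Verma module, and the latter has a unique maximal submodule, which is graded. The same argument shows that if $\pi(\eta)$ lies in the torus of $G_\La$, then every irreducible $U_\eta^\La$-module is graded and therefore extends to $U^P_\ve(\g)$.

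Let $t^\ell=s$. For $\al\in R_\k$ define $m_\al\in\{1,\ldots,\ell\}$ by $\al(t)=\ve^{(\al,\al)m_\al}$, and put $m_\al=\ell$ for $\al\notin R_\k$. Let $\zeta_t$ be the vector in the span of $R_\k$ such that $(\zeta_t,\bt^\vee)=m_\bt-1$ for the simple roots $\bt$ of $R_\k^+$. Then
\begin{equation}
\label{zeta}
\bt(t)=\ve^{2(\zeta_t+\kappa,\bt)}\quad\mbox{for all }\bt\in R_\k .
\end{equation}
Put $\theta_\al=1+e^{-\al}+\ldots+e^{-(\ell-1)\al}$ and
$$
\phi_t=\frac{e^{\zeta_t}\,\ch V(t)}{\prod_{\al\in R^+\setminus R_\k}\theta_\al}.
$$

\begin{lemma}
\label{symmetry}
The function $\phi_t$ belongs to $e^{\zeta_t}\Z[Q]$ and is invariant under the Weyl group of $K$.
\end{lemma}
\begin{proof}
Let $\al\in\Pi$ and $m=m_\al$. The rank one calculation gives $f_\al^{m-1}v\neq0$ and $f_\al^mv=0$. Twist $V(t)$ by Lusztig's automorphism $T_\al$. For degree reasons, $f_\al^{m-1}v$ is a highest vector of the twisted module. Computing the action of $\tau_{2\si_\al\mu}$ on it, we identify the twisted module with $V(t')$, where $t'=\si_\al(t)\ve^{2m\al}$. Hence
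$$
\ch V(t')=\si_\al\bigl(e^{(m-1)\al}\ch V(t)\bigr).
$$
If $\al\in R_\k$, then $t'=t$ and $\si_\al\zeta_t=\zeta_t-(m-1)\al$, and $\si_\al$ permutes $R^+\setminus R_\k$. If $\al\notin R_\k$, then $t'=\si_\al t$, $\zeta_{t'}=\si_\al\zeta_t$, and $\si_\al(e^{(\ell-1)\al}\theta_\al)=\theta_\al$. In both cases
\begin{equation}
\label{reflect}
t'^\ell=\si_\al s,\qquad\phi_{t'}=\si_\al\phi_t .
\end{equation}

We claim that, for all $t$ and all $\bt\in R^+$, the function $\phi_t$ is $\si_\bt$-invariant if $\bt\in R_\k$, and has no pole along $\theta_\bt=0$ if $\bt\notin R_\k$. Suppose that $\bt$ is simple. The first case is (\ref{reflect}). In the second case, all graded composition factors of $V(t)$ over the rank one subalgebra of $\bt$ have dimension $\ell$, so $\theta_\bt$ divides $\ch V(t)$. Since the polynomials $\theta_\al$ are pairwise coprime, the claim follows. If $\bt$ is not simple, choose $\al\in\Pi$ such that $\si_\al\bt$ has smaller height, and use (\ref{reflect}) and induction on the height.

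Thus $e^{-\zeta_t}\phi_t$ is a Laurent polynomial. Its coefficients are integers because the highest term of the denominator is $1$.
\end{proof}

\begin{thm}
\label{semisimple}
Let $\ell>1$ be odd, and prime to $3$ in type $G_2$. Every irreducible $U_s$-module has dimension $c\ell^d$ for an integer $c$ such that $s^c\in Z(K)^\ell$. The algebra $U_s$ has a small module if and only if $s\in Z(K)^\ell$.
\end{thm}
\begin{proof}
Write $\phi_t=\sum_{\nu\in Q}n_\nu e^{\zeta_t+\nu}$. Then $\dim V(t)=c\ell^d$ with $c=\sum n_\nu$. Put $\nu'=\sum n_\nu\nu\in Q$. By Lemma \ref{symmetry}, the vector $c\zeta_t+\nu'$ is invariant under the Weyl group of $K$, so it is orthogonal to $R_\k$. By (\ref{zeta}), the element $z=t^c\ve^{2\nu'-2c\kappa}$ is killed by $R_\k$. Thus $z\in Z(K)$ and $z^\ell=s^c$. This proves the first statement and necessity in the second.

Conversely, let $s=z^\ell$ with $z\in Z(K)$. Then $z\ve^{2\kappa}$ is admissible for $(s,\kappa)$. Corollary \ref{upper} provides an irreducible module of dimension at most $\ell^d$, which is small by the first statement.
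\end{proof}

For instance, the even sphere corresponds to $K=Spin(2n)\subset Spin(2n+1)$, whose centre has order $4$. So for every odd $\ell>1$, the operator realization from \cite{M1} yields an irreducible module of dimension $\ell^n$.

\begin{corollary}
\label{necessity}
If $U^\La_\eta$ has a small module for every $\eta$, then $\ell$ is good and prime to $|\La/Q|$.
\end{corollary}
\begin{proof}
Let $s\in T$, and let $\pi(\eta)$ be its image in $G_\La$. An irreducible submodule of a small $U^\La_\eta$-module extends to a $U_{s'}$-module, where $s'$ is another lift of $\pi(\eta)$. By Theorem \ref{semisimple}, $s'\in Z(K)^\ell$.

For central $s$ this shows that every element of $Z(G_\La)$ is an $\ell$-th power in $Z(G_\La)$. So $\ell$ is prime to $|\La/Q|$; this is the obstruction found in \cite{CS}.

Now let $p$ be a bad prime dividing $\ell$. Being odd, it is the coefficient of the highest root at some $\al\in\Pi$. Choose $s$ with $\al(s)=e^{2\pi i/p}$ and $\bt(s)=1$ for the other simple roots $\bt$. Then $R_\k$ contains these $\bt$ and the highest root, so $pQ\subset\Z R_\k$ and $Z(K)^\ell\subset Z(G)$. But $s'$ is not central, which is a contradiction.
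\end{proof}

\appendix
\section{}
The following lemma is the De Concini--Kac--Procesi bound. It is used only to turn the inequality of Corollary \ref{upper} into an equality and to conclude irreducibility. We include a proof in order to avoid the further conditions on $\ell$ made in \cite{Se}. Reduction modulo $p$ was applied to this question by Cantarini for prime $\ell$ in type $A$, \cite{Ca}. A related count of ranks over $p$-th powers appears in \cite{Ti}.

\begin{lemma}
\label{lower}
Suppose that $\ell$ is good. Let $O$ be a class of dimension $D$, and $g\in O\cap G^0$. Then the dimension of every irreducible $U_g$-module is divisible by $\ell^{D/2}$.
\end{lemma}
\begin{proof}
Fix a prime $p$ dividing $\ell$ and write $\ell=p^am$ with $m$ prime to $p$. We prove divisibility by $p^{aD/2}$. Let $\o\subset\C$ be a valuation ring of $\C$ with residue field $\Bbbk$ of characteristic $p$. The field $\Bbbk$ is algebraically closed.

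\emph{Step 1: choice of $g$.} By (F4), we may assume that $g\in N_+T$ has Jordan decomposition $su$ with $s\in T$, and that the centralizer of $Z(K)^\circ$ is a standard Levi subgroup. By the reduction theorem of De Concini and Kac, \cite{DK2}, every irreducible $U_g$-module is parabolically induced from the corresponding Levi subalgebra. For $z\in Z(K)^\circ$, twist the inducing module by the automorphism $\tau_{2\mu}\mapsto\mu(z)\tau_{2\mu}$ of that subalgebra and induce again. This gives a $U_{z^\ell g}$-module of the same dimension. So we may replace $s$ with any point of $Z(K)^\circ s$ that has centralizer $K$.

By (\ref{torsion}), the order of $Z(K)/Z(G)Z(K)^\circ$ is prime to $p$. Hence we may assume that all $\al(s)$, $\al\in R$, are roots of unity of order prime to $p$. Then $s\in T(\o)$, and the centralizer of its reduction has root system $R_\k$.

In good characteristic, the unipotent classes of $K$ have the same Bala--Carter parametrization and the same dimensions as over $\C$, \cite{Car,Pr1}. Choose $u\in K(\o)$ in the unipotent radical of the appropriate distinguished parabolic subgroup of a Levi subgroup, so that it is a Richardson element both over $\C$ and over $\Bbbk$. Then $g=su\in G(\o)$ lies in $O$, and the class of its reduction $\bar g$ has dimension $D$. Put $\tilde G=GL(n)$ if $G=SL(n)$, and $\tilde G=G$ otherwise. By Richardson's separability theorem, \cite[I.5]{SS}, the differential of the map $\tilde G_\Bbbk\to G_\Bbbk$, $y\mapsto y\bar gy^{-1}$, has rank $D$.

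\emph{Step 2: the generic fibre.} Consider a simple quotient $\Sigma$ of the algebra $U_\ve\tp_{Z_0}\C(O)$. It has dimension $\delta^2$ over its centre $Z$, and $Z$ is an extension of $\C(O)$ of some degree $k$. The numbers $\delta$ obtained in this way are the dimensions of the irreducible modules at a general point of $O$, hence at every point by (F4). We claim that $k$ is prime to $p$.

For $\al\in\Pi$ and $y\in U_\hbar$ of degree $\nu$,
\begin{equation}
\label{ad}
\ad(e_\al^{(\ell)})y=\sum_{j=0}^\ell(-1)^jq_\al^{j(\ell-1)}q^{j(\al,\nu)}e_\al^{(\ell-j)}\,y\,e_\al^{(j)} .
\end{equation}
The last coefficient is $-1$ modulo $\hbar$, and $\hbar e_\al^{(\ell)}$ is a unit times $e_\al^\ell$. So on $U_\ve$ this operator is the sum of the derivation $[e_\al^{(\ell)},-]$ and an operator that preserves all graded two-sided ideals. The same holds for $\ad(f_\al^{(\ell)})$, with $f_\al\tau_\al$ in place of $e_\al$.

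The kernel $\mathfrak P$ of $U_\ve\to\Sigma$ is a minimal prime over the $\Ul_\ve$-stable ideal $J(O)U_\ve$. Therefore it is graded, and it is stable under these derivations by \cite[3.3.3]{Dix}. So $\mathfrak P$ is $\Ul_\ve$-stable.

Let $Z'$ be the centre of $U_\ve/\mathfrak P$; its fraction field is $Z$. Since $Z'$ commutes with all $\tau_{2\mu}$, its degrees lie in $\ell Q$. Hence it is killed by $\ad(e_\al)$ and $\ad(f_\al)$. By (\ref{ad}) it is stable under the $\ell$-th divided powers, and by the coproduct formula they act on it as derivations. A derivation of $\C(O)$ extends to $Z$ uniquely. Therefore these operators define an action of $\g$ on $Z$, in which $\h$ acts on $Z'$ by the degree divided by $\ell$.

The intersection of $Z'$ with the image of $A_\ve$ is a locally finite $\g$-algebra with weights in $Q$. By Lemma \ref{finite}, it contains $\C[\bar O]$ and has fraction field $Z$. Hence $Z=\C(G/H)$ for a subgroup $H$ such that $Z(G)G_g^\circ\subset H\subset G_g$, where $G_g$ is the centralizer of $g$. So $k$ divides the order of $G_g/Z(G)G_g^\circ$.

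Every element of this finite group is represented by a semisimple $y\in G_g$. As $K$ is connected, $s$ and $y$ lie in a common maximal torus. Their connected centralizer $C$ is reductive of maximal rank and contains $g$, so $y\in Z(C)\subset G_g$. By (\ref{torsion}), the order of $Z(C)/Z(G)Z(C)^\circ$ is prime to $p$. The claim follows.

\emph{Step 3: reduction.} Let $\mathfrak V\subset\C(\tilde G)$ be the local ring of $\tilde G_\o$ at the generic point of the special fibre. It is a Gauss valuation ring with residue field $\Bbbk(\tilde G)$. The map $y\mapsto ygy^{-1}$ embeds $\C(O)$ in $\C(\tilde G)$. It sends $\o[G^0]$ to $\mathfrak V$, because the class of $\bar g$ meets the big cell.

Let $\Sigma_{\mathfrak V}$ be the $\mathfrak V$-span of the image of $U_\Z$ in $\Sigma\tp_{\C(O)}\C(\tilde G)$. By (F1) and (F2), this algebra is a finitely generated torsion-free $\mathfrak V$-module, so it is free of rank $k\delta^2$. Let $\bar\Sigma$ be its reduction, an algebra of dimension $k\delta^2$ over $\Bbbk(\tilde G)$.

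The image of $\ve$ in $\Bbbk$ is a root of the $m$-th cyclotomic polynomial. By (F1), the $m$-th powers of the generators of $U_\Z$ are central in $\bar\Sigma$. By (F2), the image of every element of $\o[G^0]$ in $\bar\Sigma$ is then the $p^a$-th power of a central element. By Step 1, among these images there are $\varphi_1,\ldots,\varphi_D\in\Bbbk(\tilde G)$ with linearly independent differentials. They are $p$-independent, so
$$
\Bbbk(\tilde G)[Y_1,\ldots,Y_D]/(Y_1^{p^a}-\varphi_1,\ldots,Y_D^{p^a}-\varphi_D)
$$
is a field of degree $p^{aD}$ over $\Bbbk(\tilde G)$. The algebra $\bar\Sigma$ is a vector space over this field. Thus $p^{aD}$ divides $k\delta^2$, and $p^{aD/2}$ divides $\delta$ by Step 2.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} H. H. Andersen, \emph{The strong linkage principle for quantum groups at roots of 1}, J. Algebra \textbf{260} (2003), 2--15.
\bibitem{APW} H. H. Andersen, P. Polo, K. Wen, \emph{Representations of quantum algebras}, Invent. Math. \textbf{104} (1991), 1--59.
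\bibitem{BK} E. Backelin, K. Kremnizer, \emph{Global quantum differential operators on quantum flag manifolds, theorems of Duflo and Kostant}, arXiv:1106.4343.
\bibitem{Bo} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.
\bibitem{BM} T. Braden, R. MacPherson, \emph{From moment graphs to intersection cohomology}, Math. Ann. \textbf{321} (2001), 533--551.
\bibitem{Ca} N. Cantarini, \emph{Mod-$p$ reduction for quantum groups}, J. Algebra \textbf{202} (1998), 357--366.
\bibitem{CCC} N. Cantarini, G. Carnovale, M. Costantini, \emph{Spherical orbits and representations of $U_\ve(\g)$}, Transform. Groups \textbf{10} (2005), 29--62.
\bibitem{CS} G. Carnovale, I. I. Simion, \emph{On small modules for quantum groups at roots of unity}, arXiv:1512.04724.
\bibitem{Car} R. W. Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.
\bibitem{DK1} C. De Concini, V. G. Kac, \emph{Representations of quantum groups at roots of 1}, Progr. Math. \textbf{92} (1990), 471--506.
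\bibitem{DK2} C. De Concini, V. G. Kac, \emph{Representations of quantum groups at roots of 1: reduction to the exceptional case}, Adv. Ser. Math. Phys. \textbf{16A} (1992), 141--150.
\bibitem{DKP} C. De Concini, V. G. Kac, C. Procesi, \emph{Quantum coadjoint action}, J. Amer. Math. Soc. \textbf{5} (1992), 151--189.
\bibitem{DP} C. De Concini, C. Procesi, \emph{Quantum groups}, Lecture Notes in Math. \textbf{1565} (1993), 31--140.
\bibitem{Dix} J. Dixmier, \emph{Enveloping algebras}, Amer. Math. Soc., 1996.
\bibitem{F1} P. Fiebig, \emph{Centers and translation functors for the category $\mathcal O$ over Kac--Moody algebras}, Math. Z. \textbf{243} (2003), 689--717.
\bibitem{F2} P. Fiebig, \emph{Sheaves on moment graphs and a generalization of Verma flags}, Adv. Math. \textbf{217} (2008), 683--712.
\bibitem{Gr} F. D. Grosshans, \emph{Algebraic homogeneous spaces and invariant theory}, Lecture Notes in Math. \textbf{1673}, Springer, 1997.
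\bibitem{HL} K. Habiro, T. T. Q. L\^e, \emph{Unified quantum invariants for integral homology spheres associated with simple Lie algebras}, Geom. Topol. \textbf{20} (2016), 2687--2835.
\bibitem{Ho} R. Hotta, \emph{On Joseph's construction of Weyl group representations}, Tohoku Math. J. \textbf{36} (1984), 49--74.
\bibitem{Hu} J. E. Humphreys, \emph{Modular representations of simple Lie algebras}, Bull. Amer. Math. Soc. \textbf{35} (1998), 105--122.
\bibitem{Ja1} J. C. Jantzen, \emph{Einh\"ullende Algebren halbeinfacher Lie-Algebren}, Springer, 1983.
\bibitem{Ja2} J. C. Jantzen, \emph{Lectures on quantum groups}, Amer. Math. Soc., 1996.
\bibitem{Jo} A. Joseph, \emph{On the variety of a highest weight module}, J. Algebra \textbf{88} (1984), 238--278.
\bibitem{JL} A. Joseph, G. Letzter, \emph{Local finiteness of the adjoint action for quantized enveloping algebras}, J. Algebra \textbf{153} (1992), 289--318.
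\bibitem{Kr} K. Kremnizer, \emph{Proof of the De Concini--Kac--Procesi conjecture}, arXiv:math/0611236.
\bibitem{LMM} I. Losev, L. Mason-Brown, D. Matvieievskyi, \emph{Unipotent ideals and Harish-Chandra bimodules}, arXiv:2108.03453.
\bibitem{LTV} I. Losev, A. Tsymbaliuk, T. Vu, \emph{On De Concini--Kac forms of quantum groups}, arXiv:2601.06696.
\bibitem{MM} L. Mason-Brown, D. Matvieievskyi, \emph{Unipotent ideals for spin and exceptional groups}, J. Algebra \textbf{615} (2023), 358--454.
\bibitem{MS} E. Miller, B. Sturmfels, \emph{Combinatorial commutative algebra}, Springer, 2005.
\bibitem{M1} A. Mudrov, \emph{Star-product on complex sphere $\mathbb S^{2n}$}, arXiv:1608.07771.
\bibitem{M2} A. Mudrov, \emph{Vector bundles on quantum conjugacy classes}, arXiv:2201.04568.
\bibitem{Po} V. L. Popov, \emph{Contraction of the actions of reductive algebraic groups}, Math. USSR-Sb. \textbf{58} (1987), 311--335.
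\bibitem{Pr1} A. Premet, \emph{Nilpotent orbits in good characteristic and the Kempf--Rousseau theory}, J. Algebra \textbf{260} (2003), 338--366.
\bibitem{Pr2} A. Premet, \emph{Commutative quotients of finite $W$-algebras}, Adv. Math. \textbf{225} (2010), 269--306.
\bibitem{Pr3} A. Premet, \emph{Multiplicity-free primitive ideals associated with rigid nilpotent orbits}, Transform. Groups \textbf{19} (2014), 569--641.
\bibitem{PT} A. Premet, L. Topley, \emph{Modular representations of Lie algebras of reductive groups and Humphreys' conjecture}, Adv. Math. \textbf{392} (2021), 108024.
\bibitem{Se} A. Sevostyanov, \emph{Q-W-algebras, Zhelobenko operators and a proof of De Concini--Kac--Procesi conjecture}, arXiv:2102.03208.
\bibitem{Sl} P. Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. \textbf{815}, Springer, 1980.
\bibitem{So} W. Soergel, \emph{Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. \textbf{3} (1990), 421--445.
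\bibitem{Sp} N. Spaltenstein, \emph{On the fixed point set of a unipotent element on the variety of Borel subgroups}, Topology \textbf{16} (1977), 203--204.
\bibitem{SS} T. A. Springer, R. Steinberg, \emph{Conjugacy classes}, Lecture Notes in Math. \textbf{131} (1970), 167--266.
\bibitem{Ta} T. Tanisaki, \emph{Quantized flag manifolds and non-restricted modules over quantum groups at roots of unity}, arXiv:2109.03319.
\bibitem{Ti} A. Tikaradze, \emph{An analogue of the Kac--Weisfeiler conjecture}, preprint.
\end{thebibliography}

\end{document}
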